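\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}{Proposition}
\newtheorem{lma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\hX}{\widehat{X}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Bounds on Hofer's norm and volume-filling embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in all sufficiently high dimensions symplectic embeddings are governed by volume and by one capacity. A compact subset of $\C^n$ with connected complement embeds into a connected symplectic manifold as soon as its volume is smaller than that of the manifold, and its cylindrical capacity is smaller than the Gromov width of the manifold divided by a dimensional constant. In particular, every connected symplectic manifold of finite volume and high dimension has packing stability, with a threshold that is determined up to a constant by its volume and its Gromov width. Both statements are false in dimension four. The proof rests on a uniform bound on the positive part of Hofer's norm, obtained by letting a relation in the Hamiltonian group of the disk act on many coordinates at once.
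\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

There are two classical obstructions to symplectic embeddings. The first is volume. The second, found by Gromov \cite{Gr}, is two-dimensional: a ball does not fit into a thinner cylinder. Floer theory refines the second obstruction into spectral invariants and barcodes, but these refinements tend to remain on the scale of a single capacity. For example, Kislev and Shelukhin \cite{KS} bound the lengths of finite bars by the spectral norm. In projective spaces and related settings they bound the latter uniformly over all Hamiltonians, and they use ball embeddings to show that several of these bounds are sharp.

This raises a basic question. Is there any rigidity of symplectic embeddings that comes neither from volume, nor from a capacity comparable to Gromov's? In dimension four there is. The ECH capacities interpolate between the two obstructions, and Cristofaro-Gardiner and Hind \cite{CGH} used them to find bounded domains that cannot be filled by equal balls, however small. We show that in high dimensions the answer is no.

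Let $D(a)\subset\C$ be the open disk of area $a$, let $B(a)\subset\C^n$ be the open ball of capacity $a$, and let $Z(a)=D(a)\times\C^{n-1}$. Volumes are computed with $\omega^n/n!$. Symplectic manifolds have no boundary, but need not be compact. The Gromov width $c_G(M)$ is the supremum of the numbers $a$ for which $B(a)$ embeds symplectically into $M$. For a non-empty compact set $K\subset\C^n$ we write $K\hookrightarrow M$ if some neighborhood of $K$ embeds symplectically into $M$, and we put
\[c_Z(K)=\inf\{a\,|\,K\hookrightarrow Z(a)\}.\]

\begin{thm}\label{thm:main}
There exist an integer $n_0$, and a constant $C_n$ for each $n\geq n_0$, with the following property. Let $M$ be a connected symplectic manifold of dimension $2n$, and let $K\subset\C^n$ be a compact set with connected complement. If
\[C_n\cdot c_Z(K)<c_G(M),\]
then $K\hookrightarrow M$ if and only if $\vol(K)<\vol(M)$.
\end{thm}

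Thus the embedding problem is solved with the loss of a constant factor in capacity and with no loss in volume. The target may be, for instance, one ball of capacity $2C_n$ with an extremely thin and long tentacle attached. It then accommodates as many disjoint unit balls as its volume allows.

\begin{rmk}
The hypothesis on the complement is needed. The boundary of a long ellipsoid has volume zero and bounded cylindrical capacity. By Stokes' theorem, each symplectic copy of it in $\C^n$ encloses the volume of the ellipsoid, so it does not fit into a fixed ball.
\end{rmk}

The closest earlier result is due to Guth \cite{Gu}, who treated the case where source and target are polydisks, with the loss of a constant in both capacity and volume. We use his theorem below. For arbitrary targets, McDuff and Polterovich \cite{MP} and Schlenk \cite{Sc} proved asymptotic statements: the filled proportion of the volume tends to $1$ as the balls, or the ellipsoids and polydisks, become thin. Recently, packings of a ball by balls were determined exactly in every dimension at least six \cite{OA}.

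\subsection{Packing stability}

For $M$ of finite volume, let $p_k(M)$ be the supremum of the proportion of $\vol(M)$ that can be covered by $k$ disjoint symplectic balls of equal capacity. One says that $M$ has \emph{packing stability} if $p_k(M)=1$ for all large $k$. Biran \cite{Bi} discovered this property for closed rational four-manifolds. It was extended to closed rational manifolds of all dimensions by Buse and Hind \cite{BH}, to closed four-manifolds by Buse, Hind and Opshtein \cite{BHO}, and to compact four-manifolds with smooth boundary by Edtmair \cite{Ed}. The expectation that it always holds (cf. \cite{CHLS}) was refuted in dimension four in \cite{CGH}. It turns out to be correct in high dimensions, in a uniform way.

\begin{cor}\label{cor:packing}
Let $M$ be connected, of finite volume, and of dimension $2n\geq 2n_0$. Put $k_0=n!\vol(M)/c_G(M)^n$. Then $p_k(M)=1$ for all $k\geq C_n^n\,k_0$, while $p_k(M)<1$ for $k<k_0$.
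\end{cor}

\begin{proof}
Let $k\geq C_n^nk_0$ and $a<(n!\vol(M)/k)^{1/n}$, so that $C_na<c_G(M)$. Place $k$ disjoint closed balls of capacity $a$ along the axis of a cylinder, and apply Theorem \ref{thm:main} to their union. The second assertion follows from the definition of $c_G$.
\end{proof}

The same proof applies to packings by small copies of any compact star-shaped domain. By \cite{CGH}, it also shows that Theorem \ref{thm:main} fails for $n=2$. Taking $M$ to be a ball, we obtain the size of the smallest ball that contains a given set.

\begin{cor}
Let $n\geq n_0$, let $K\subset\C^n$ be compact with connected complement, and put $v=(n!\vol(K))^{1/n}$. Then
\[\max\{c_Z(K),v\}\ \leq\ \inf\{a\,|\,K\hookrightarrow B(a)\}\ \leq\ \max\{C_n\,c_Z(K),v\}.\]
\end{cor}

\subsection{A uniform bound on the positive part of Hofer's norm}

Our tool is a uniform bound of the kind that \cite{KS} establishes for the spectral norm. It concerns instead the positive part of Hofer's norm (see \cite{Mc}), which can be converted into embeddings. We write $(h\otimes W)(z,z')=h(z)W(z')$.

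\begin{thm}\label{thm:bound}
For each sufficiently large $N$ there are a constant $E$ and a function $W\in C_c^\infty(\C^{N-1})$, with $W\geq0$ everywhere and $W\geq1$ on $[-1,2]^{2N-2}$, such that the following holds. Let $h\in C_c^\infty(D(2))$ be radial with $\int h=0$. Then there is a smooth family of time-dependent Hamiltonians $G^s$, $s\in[0,1]$, supported in a compact subset of $(-E,E)^{2N}$, such that
\[G^0=0,\qquad G^s\leq E,\qquad \phi^1_{G^s}=\phi^s_{h\otimes W}.\]
\end{thm}

The point is that $E$ depends neither on the amplitude of $h$, nor on the scale on which $h$ oscillates. On surfaces, by contrast, radial Hamiltonians with zero integral and small support can have arbitrarily large Hofer norm \cite{CGHS,PS}.

Here is the idea of the proof. Write $f\preceq g$ if the flow of $f$ is dominated by the flow of $g$, up to an error that stays bounded for all time. By Banyaga's theorem \cite{Ba}, the time-one map of $h$ satisfies a relation among its conjugates with exponent sum $1$. We let this relation act on $m$ coordinates simultaneously, and realize it over a disk with holes in one further coordinate. Suppressing a common weight, this gives
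\begin{equation}\label{eq:idea}
m\cdot h\preceq A(h)\cdot q .
\end{equation}
Here $q$ is one fixed radial function with zero integral, which accounts for the holes, and the constant $A(h)$ \emph{does not depend on $m$}. We may take $h=q$. For $m>A(q)$ we conclude that $q\preceq0$, and then that $h\preceq0$ for every $h$.

Theorem \ref{thm:bound} is proved in Section \ref{sec:pants}. In Section \ref{sec:compress} we use it to compress the region under the graph of a Hamiltonian into a bounded body of small volume with one thin spike attached. In Section \ref{sec:empty} we place $K$ under a graph with almost no waste of volume, and in Section \ref{sec:fill} we thread the spike through $M$.

Several ingredients are borrowed. The relation between Hofer's norm and regions under graphs goes back to Lalonde and McDuff \cite{LM}. The commutator estimates are those of Eliashberg and Polterovich \cite{EP}, and Lemma \ref{lma:stack} is a form of Sikorav's trick \cite{HZ}. Lemma \ref{lma:shift} uses the mechanism behind Chekanov's isotopies of product tori \cite{Ch}. Filling a manifold by cubes joined by thin tubes is a method of Katok \cite{Ka} and Schlenk \cite{Sc}. Banyaga's theorem was applied to packing stability by Edtmair \cite{Ed}.

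\section{Preliminaries}

Throughout, $n=N+1$ and $X=\C^N$. We use the convention $\iota_{X_H}\omega=-dH$. The time variable of a Hamiltonian $H$ is $\theta$, its flow is $\phi_H^\theta$, and the endpoint of the flow is $\phi_H$. The path $\phi_H^\theta\phi_G^\theta$ is generated by $H\#G=H+G\circ(\phi^\theta_H)^{-1}$. Functions \emph{commute} if their Poisson bracket vanishes.

\subsection{Suspensions}\label{sec:susp}

Let $\hX=X\times\R^2\cong\C^n$, with coordinates $(x,I,\theta)$ and form $\omega+d\theta\wedge dI$. The suspension of $H$ is the symplectomorphism
\[\Psi_H(x,I,\theta)=\big(\phi_H^\theta x,\ I+H_\theta(\phi_H^\theta x),\ \theta\big).\]
It satisfies $\Psi_{H\#G}=\Psi_H\Psi_G$, and it maps $\{I\leq c\}$ onto $\{I\leq c+H\}$.

Let $\psi_{r,\theta}$ be a smooth family of Hamiltonian diffeomorphisms with $\psi_{0,\theta}=\psi_{r,0}=\id$. Let $G^r_\theta$ and $F^r_\theta$ generate its variations in $\theta$ and in $r$, both normalized to vanish at a point fixed by the whole family. The identity $\partial_rG+dG(X_F)=\partial_\theta F$ says that
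\begin{equation}\label{eq:flat}
r\mapsto\Psi_{G^r}\ \text{ is the Hamiltonian isotopy of }\hX\text{ generated by }F^r_\theta(x).
\end{equation}
If the paths $\theta\mapsto\psi_{r,\theta}$ are smooth loops of period $1$, this isotopy descends to $X\times\R\times\R/\Z$. We identify the part $\{I>0\}$ of this space with $X\times(\C\setminus 0)$ by $z=\sqrt{I/\pi}\,e^{-2\pi i\theta}$.

\subsection{A one-sided norm on paths}

Let $P\subset X$ be an open cube, and let $\gamma=(\gamma_s)_{s\in[0,1]}$ be a smooth path in $\Ham_c(P)$ with $\gamma_0=\id$. We say that a smooth family $G^s$ of Hamiltonians, supported in one compact subset of $P$, \emph{represents} $\gamma$ if $G^0=0$ and $\phi^1_{G^s}=\gamma_s$. Let $\nu_P(\gamma)$ be the infimum of $\max G$ over such families. The formula for $H\#G$ shows that $\nu_P$ is subadditive under pointwise products. It is also invariant under conjugation by any smooth path in $\Ham_c(P)$. For $f,g\in C_c^\infty(P)$ put
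\[\nu_P(f|g)=\nu_P\big(\phi_g^{-s}\phi_f^s\big).\]
This quantity satisfies the triangle inequality.

\begin{lma}\label{lma:rules}
The following statements hold.
\begin{enumerate}
\item $\nu_P(f|g)\leq\max(f-g)$.
\item If $f$ commutes with $f'$, and $g$ commutes with $g'$, then
\[\nu_P(f+f'|g+g')\leq\nu_P(f|g)+\nu_P(f'|g').\]
\item If $\sigma=\phi^1_F$, the paths $[\sigma,\gamma_s]^{\pm1}$ are represented by families with $|G^s|\leq2\max|F|$.
\item For each ball there are $P$ and $E$ such that $\nu_P(f\circ\phi_F^{-1}|f)\leq E$ whenever $f$ and $F$ are supported in this ball.
\end{enumerate}
\end{lma}

\begin{proof}
For (1), the path $\theta\mapsto\phi_g^{-s\theta}\phi_f^{s\theta}$ is generated by $s(f-g)\circ\phi_g^{s\theta}$. For (2), write
\[\phi_{g+g'}^{-s}\phi^s_{f+f'}=\phi_g^{-s}\big(\phi_{g'}^{-s}\phi_{f'}^s\big)\phi_g^{s}\cdot\phi_g^{-s}\phi_f^s .\]
For (3), use the paths $\theta\mapsto[\phi_F^\theta,\gamma_s]^{\pm1}$, which are constant for $s=0$. For (4), let $\tau$ displace the ball, and put $\gamma_s=\phi_f^{-s}$ and $\sigma=\phi_F$. The path in question is $[\gamma_s,\sigma]=[[\gamma_s,\tau],\sigma]$. This is the product of $[\gamma_s,\tau]$ and a conjugate of its inverse, so (3) applies with $\tau$ in place of $\sigma$.
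\end{proof}

We write $f\preceq g$, \emph{with bound $E$}, if
\[\nu_P(Tf|Tg)\leq E\quad\text{for all }T>0,\qquad\text{where }P=(-E,E)^{2N}.\]
We write $f\approx g$ if $f\preceq g$ and $g\preceq f$. The relation $\preceq$ is transitive and compatible with positive scalars. By Lemma \ref{lma:rules}, it is implied by $f\leq g$, and relations can be added when their left sides commute and their right sides commute. In particular a common term that commutes with both sides can be cancelled. Moreover $f\approx f\circ\psi^{-1}$ for every Hamiltonian diffeomorphism $\psi$. Here $\psi$ need not have compact support, since we may cut off its Hamiltonian away from the trace of $\supp f$. The bound depends only on a ball that contains this trace.

\subsection{Stacking and sweeping}

\begin{lma}\label{lma:stack}
Let $\Pi$ be a closed cube inside the open cube $P$. Consider a rectangular array of cubes of small side $\kappa$ in $\Pi$. Let $\vartheta$ be supported in the interior of its corner cube, and let $\vartheta_v$ be the translates of $\vartheta$ to the cubes of the array. For real numbers $a_v$ put
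\[f=\sum_v a_v\vartheta_v,\qquad g=\Big(\sum_v a_v\Big)\vartheta .\]
Then the paths $(\phi_g^{-s}\phi_f^s)^{\pm1}$ are represented by families with $|G^s|\leq C\kappa$, where $C$ depends only on $\Pi$ and $P$.
\end{lma}

\begin{proof}
Let $e$ be one step of the array in a coordinate direction. Cutting off a linear function, we find $\sigma\in\Ham_c(P)$ that agrees on $\Pi$ with the translation by $e$ and has a Hamiltonian of size $O(\kappa)$. Let $f'$ be obtained from $f$ by moving all coefficients of each row in the direction $e$ to the first cube of that row. Then
\[f-f'=B\circ\sigma^{-1}-B,\qquad B=\sum_v\Big(\sum_{j\geq1}a_{v+je}\Big)\vartheta_v .\]
All these functions commute, so $\phi_{f'}^{-s}\phi_f^s=[\sigma,\phi_B^s]$. Apply Lemma \ref{lma:rules}(3), and repeat in each of the $2N$ directions.
\end{proof}

The next lemma turns one-sided bounds into embeddings. It is the reason for working with paths rather than with single diffeomorphisms.

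\begin{lma}\label{lma:sweep}
Let $J$ be a bounded open interval, and let $H,H'\geq0$ be compactly supported in $P\times J$. Suppose that $\nu_P(\phi_{sH'}^{-1}\phi_{sH})<E$. Then for each $\eta>0$ there is a symplectomorphism of $\hX$, supported in $P\times(-\eta,\infty)\times J$, that maps $\{I\leq H\}$ into $\{I\leq H'+2E/|J|\}$.
\end{lma}

\begin{proof}
After reparametrizing time, the path is represented by Hamiltonians $L^s\leq 2E/|J|$ with compact support in $P\times J$. Put $G^s=sH'\#L^s$. Then
\[G^0=0,\qquad \phi_{G^s}=\phi_{sH},\qquad G^s\leq H'+2E/|J|.\]
By \eqref{eq:flat}, the maps $\Xi_s=\Psi_{sH}\Psi_{G^s}^{-1}$ form a Hamiltonian isotopy, generated by a function of $(x,\theta)$ with compact support in $P\times J$. For every $s$, the map $\Xi_s$ sends the fixed set $O=\{I>H'+2E/|J|\}$ into $\{I>sH\}\subset\{I>0\}$.

Multiply the generating function by a function of $I$ that equals $1$ for $I\geq0$ and vanishes for $I\leq-\eta/2$. The new isotopy $\Xi'_s$ agrees with $\Xi_s$ on $O$. Hence $\Xi_1'(O)\subset\{I>H\}$, and $(\Xi'_1)^{-1}$ is the required map.
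\end{proof}

\section{Relations acting on many coordinates}\label{sec:pants}

In this section we prove Theorem \ref{thm:bound}. Let $N=m+3$, write the coordinates of $X$ as $(z_0,\dots,z_m,y_1,y_2)$, and put
\[p_i=\pi|z_i|^2,\qquad \ell=\pi|y_1|^2-\pi|y_2|^2,\qquad \xi_i=p_i/\ell .\]
Fix a non-zero smooth function $Y\geq0$ of $(|y_1|^2,|y_2|^2)$ with compact support in $\{1<\ell<2\}$. \emph{In the relations $\preceq$ and $\approx$ of this section, both sides are tacitly multiplied by $Y$.}

We may treat $\ell$ as a parameter when we conjugate. Indeed, a Hamiltonian of the form $G(z,\ell)$ preserves $\ell$, moves $z$ by the flow of $G(\cdot,\ell)$, and only rotates $y_1$ and $y_2$.

\subsection{Shifting an action variable}

\begin{lma}\label{lma:shift}
There is a constant $a_0$, depending only on $Y$, with the following property. Let $f$ be a smooth function of $\xi_i$, of $|y_1|^2,|y_2|^2$, and of finitely many commuting functions that do not involve $z_i$ and are invariant under rotations of $y_1$ and $y_2$. Suppose that $fY$ has compact support, that $f=0$ for $\xi_i\leq a_0$, and that $\sum_{j\in\Z}f(\xi_i+j,\cdot)=0$. Then $f\approx0$.
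\end{lma}

\begin{proof}
The function $\ell$ generates the loop $\psi_\theta=\mathrm{diag}(e^{2\pi i\theta},e^{-2\pi i\theta})$, which is contractible in $SU(2)$. The loops of a fixed contraction have quadratic Hamiltonians, and these are bounded by some number $a_0-1$ on a ball containing $\supp Y$. Take $(I,\theta)$ to be the polar coordinates of $z_i$. By \eqref{eq:flat}, on the set $\{I\geq a_0,\ y\in\supp Y\}$ the map
\[(y,I,\theta)\mapsto(\psi_\theta y,\ I+\ell,\ \theta)\]
is the endpoint of a Hamiltonian isotopy that stays in $\{I\geq1\}$. It replaces $\xi_i$ by $\xi_i+1$.

Now put $B=\sum_{j\geq0}f(\xi_i-j,\cdot)$. Then $BY$ has compact support, $B$ vanishes for $\xi_i\leq a_0$, and $f=B-B(\xi_i-1,\cdot)$. After multiplication by $Y$, these two terms commute and are conjugate.
\end{proof}

We call $\sum_jf(\xi+j)$ the periodization of $f$. Fix a smooth function $u\geq0$ with compact support in $(a_0,\infty)$ and periodization $1$. Put
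\[\rho(\xi)=\int_\xi^\infty u,\qquad c=\int_0^\infty\rho,\qquad q=cu-\rho .\]
Then $q(\pi|z|^2)$ is a smooth radial function on $\C$, with compact support and zero integral. None of these choices depends on $m$.

For $t\geq0$ and an integer $k\geq1$ we have
\begin{equation}\label{eq:ramps}
\begin{aligned}
\rho(\xi_0-t)&\approx\rho(\xi_0)+t\,u(\xi_0),\\
\rho(\xi_0/k-t)&\approx\rho(\xi_0)+\big(kt+(k-1)c\big)\,u(\xi_0).
\end{aligned}
\end{equation}
Here both sides are to be multiplied by a compactly supported weight. The weight and $t$ may be any commuting functions as in Lemma \ref{lma:shift}. To verify \eqref{eq:ramps}, note that in each line the difference of the two sides vanishes for $\xi_0\leq a_0$ and has integral zero, and that its derivative has periodization zero. Hence its own periodization vanishes.

\subsection{A disk with holes}

Let $h\neq 0$ be a smooth function with zero integral and compact support in an open disk $\Delta\subset\C$. By Banyaga's theorem \cite{Ba}, the kernel of the Calabi homomorphism on $\Ham_c(\Delta)$ is simple. It is therefore perfect, and generated by the conjugates of $\phi_h$. Writing $\phi_h^{-1}$ as a product of commutators of words in these conjugates, we obtain a relation
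\begin{equation}\label{eq:relation}
\prod_{j=1}^k\psi_j\,\phi_h^{\eps_j}\,\psi_j^{-1}=\id,\qquad\eps_j=\pm1,\qquad\sum_{j=1}^k\eps_j=1,
\end{equation}
with $\psi_j\in\Ham_c(\Delta)$.

For an integer $L$ put $\chi(\xi)=\sum_{j=0}^{L-1}u(\xi-j)$. This function equals $1$ on an interval whose left end is fixed and whose right end tends to infinity with $L$. We translate $\Delta$ and $h$ away from the origin, and then choose $L$, so that $\chi(\pi|z|^2/\ell)=1$ on $\Delta$ for all $\ell\in[1,2]$. The numbers $k$ and $L$ depend on $h$, but not on $m$.

Let $h^*(z)$ stand for either of the two functions $h(z/\sqrt\ell)$ and $h(z)/\ell$, and put
\[H^*=\sum_{i=1}^mh^*(z_i),\qquad V=\prod_{i=1}^m\chi(\xi_i).\]

\begin{lma}\label{lma:pants}
For all sufficiently large constants $t$,
\[\sum_{j=1}^k\rho(\xi_0-t-\eps_jH^*)\,V\ \preceq\ \rho(\xi_0/k-t)\,V .\]
\end{lma}

\begin{proof}
We first work in $\C^{m+1}$. Let $H=\sum_{i=1}^mh(z_i)$. Let $V$ be a product of non-negative compactly supported functions of $z_1,\dots,z_m$ that equal $1$ on $\Delta$. Let $\zeta$ be a smooth non-increasing function that equals $1$ on a long initial interval $(-\infty,a]$ and vanishes for large arguments. We compare
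\[F_j=\zeta(p_0-\eps_jH)V\quad(1\leq j\leq k)\qquad\text{with}\qquad F_0=\zeta(p_0/k)V .\]
The diagonal action of $\psi_j$ on $z_1,\dots,z_m$ preserves $V$. It conjugates $F_j$ to
\[F_j'=\zeta(p_0-H_j)V,\qquad H_j=\eps_j\sum_{i=1}^mh(\psi_j^{-1}z_i).\]

Let $(I,\theta)$ be the polar coordinates of $z_0$, so that $I=p_0$. Divide the circle into equal arcs $J_1,\dots,J_k$, traversed in the order in which the factors of \eqref{eq:relation} are applied. Given a small $\delta>0$, choose smooth functions $0\leq\beta_j\leq2k$ of integral $1$, supported in the interior of $J_j$. We require that $|\beta_j-k|\leq\delta$ on a subarc $J_j'$ of length at least $(1-\delta)/k$. By \eqref{eq:relation}, the Hamiltonian
\[G_\theta=\sum_j\beta_j(\theta)H_j\]
generates the diagonal action of a loop in $\Ham_c(\Delta)$.

The group $\Ham_c(\Delta)$ is contractible, by Smale's theorem \cite{Sm} and Moser's argument. We first deform the $\beta_j$ linearly to one fixed choice, and then use one fixed contraction. In this way the diagonal loop is contracted through diagonal loops whose Hamiltonians are bounded by a number $a_1$ independent of $\delta$. Apply \eqref{eq:flat}, and cut off the generating function in the region $\{I\leq1\}$. We obtain a Hamiltonian diffeomorphism $\Theta$ of $\C^{m+1}$ that preserves $V$ and equals $\Psi_G$ on $\{I\geq a_1+1\}$. If $a\geq a_1+1$, it conjugates $F_0$ to
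\[F_0'=\zeta\big((I-G_\theta)/k\big)V .\]
Indeed, this is clear on the image of $\{I\geq a_1+1\}$, and on the complement of this image both functions equal $V$.

Choose $b$ so that each $F_j'$ vanishes for $p_0\geq b$. There is an area-preserving embedding of $\overline{D(b)}$ into the plane that maps $D(b')$ into the rectangle $(0,b'+\delta)\times(0,1)$ for every $b'\leq b$; see \cite[Section 3.1]{Sc}. After a linear change of the coordinates $(I,\theta)$, it yields an embedding $\sigma_j$ of $\overline{D(b)}$ into the sector over $J_j'$, such that
\[p_0\circ\sigma_j\leq k\,p_0+O(\delta).\]
We extend $\sigma_j$ to a Hamiltonian diffeomorphism of the $z_0$-plane, supported in a disk independent of $\delta$. Over the image of $\overline{D(b)}$ we have
\[(I-G_\theta)/k\leq p_0\circ\sigma_j^{-1}-H_j+O(\delta).\]
Since $\zeta$ is non-increasing and Lipschitz, and since the sectors are disjoint,
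\[\sum_jF_j'\circ\sigma_j^{-1}\leq F_0'+O(\delta).\]

The functions $F_j$ commute with each other. So do their conjugates $F'_j\circ\sigma_j^{-1}$, which have disjoint supports. All the conjugations move the supports within a ball independent of $\delta$. Lemma \ref{lma:rules} therefore gives
\[\nu_P\Big(T\sum_jF_j\,\Big|\,TF_0\Big)\leq E+T\cdot O(\delta),\]
with $P$ and $E$ independent of $T$ and $\delta$. We let $\delta\to0$.

It remains to include the parameter $\ell$ and the factor $Y$. If $h^*=h(z/\sqrt\ell)$, we take $\zeta=\rho(\cdot-t)$ and perform all the conjugations in the variables $z/\sqrt\ell$. If $h^*=h/\ell$, we take $\zeta(p)=\rho(p/\ell-t)$ and use the same conjugations for all $\ell\in[1,2]$. This is possible because they depend on $\zeta$ and $V$ only through $b$. In both cases the estimates are uniform in $\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bound}}

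Apply \eqref{eq:ramps} to each term in Lemma \ref{lma:pants}. All the functions involved commute, and $\sum\eps_j=1$. We get
\[\big(k\rho(\xi_0)+(kt+H^*)u(\xi_0)\big)V\ \preceq\ \big(\rho(\xi_0)+(kt+(k-1)c)u(\xi_0)\big)V,\]
and after cancellation,
\begin{equation}\label{eq:holes}
H^*u(\xi_0)\,V\ \preceq\ (k-1)\,q(\xi_0)\,V .
\end{equation}

Put $U=\prod_{i=1}^mu(\xi_i)$. By Lemma \ref{lma:shift}, a factor $\chi(\xi_j)$ may be replaced by $Lu(\xi_j)$. So the right side of \eqref{eq:holes} is $\approx(k-1)L^mq(\xi_0)U$. The left side is the sum of the $m$ commuting terms
\[u(\xi_0)\,h^*(z_i)\prod_{j\neq 0,i}\chi(\xi_j).\]
Exchanging $z_0$ and $z_i$, we see that each of them is $\approx L^{m-1}h^*(z_0)U$. Hence
\begin{equation}\label{eq:key}
m\cdot h^*(z_0)\,U\ \preceq\ (k-1)L\cdot q(\xi_0)\,U .
\end{equation}
One more conjugation translates $h$ back to its original position. This is the precise form of \eqref{eq:idea}.

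First take $h=q(\pi|z|^2)$ and $h^*=h(z/\sqrt\ell)$, so that $h^*(z_0)=q(\xi_0)$. Let $k_q$ and $L_q$ be the corresponding values of $k$ and $L$. \emph{From now on we assume that $m>(k_q-1)L_q$.} Then \eqref{eq:key} gives $q(\xi_0)U\preceq0$.

Next take an arbitrary $h$ with zero integral, and $h^*=h/\ell$. Then \eqref{eq:key} gives
\[h\otimes W_0\preceq0,\qquad W_0=UY/\ell,\]
where the factor $Y$ is now written explicitly.

So far the bound depends on $h$. Let $\mathcal V$ be the Fr\'echet space of smooth radial functions with zero integral and support in $\overline{D(2)}$. For $E\in\mathbb N$, let $\mathcal V_E$ consist of those $h$ for which $\pm h\otimes W_0\preceq0$ with bound $E$. These sets cover $\mathcal V$, and they are closed by Lemma \ref{lma:rules}(1). By Baire's theorem, one of them contains a non-empty open set $O$. Every $h\in\mathcal V$ is a positive multiple of a difference of two elements of $O$, and radial functions commute. Hence $h\otimes W_0\preceq0$ with bound $2E$ for all $h\in\mathcal V$.

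Finally, $W_0\geq0$ is bounded below by a positive constant on some small cube. We obtain $W$ from $W_0$ by a dilation of $X$, a translation of the last $N-1$ coordinates, and multiplication by a constant. \qed

\section{Compressing the region under a graph}\label{sec:compress}

From now on $N$ is so large that Theorem \ref{thm:bound} holds. This condition defines $n_0$. Put $Q=(0,1)^{2N}$ and $Q_k=(0,1/k)^{2N}$.

\subsection{Thin walls}

For $k\geq2$, consider two smooth functions $\alpha,\vartheta_0:\C\to[0,1]$. The function $\alpha$ equals $1$ near $[0,1]^2$ and is supported in $(-1,2)^2$. The function $\vartheta_0$ is supported in $(0,1/k)^2$. Let $d$ be the sum of the translates of $\vartheta_0$ to the $k^2$ squares that tile the unit square.

We require $\alpha$ and $\vartheta_0$ to be conjugate, by Hamiltonian diffeomorphisms of one fixed large disk, to radial functions $h_\alpha$ and $h_\vartheta$ supported in $D(2)$. Subject to this, $\int(\alpha-d)$ can be made arbitrarily small. Then the function
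\[f=\alpha^{\otimes N}-d^{\otimes N}\geq0\]
equals $1$ on the walls of the subdivision of $Q$ into $k^{2N}$ cubes, and its integral is arbitrarily small.

\begin{lma}\label{lma:walls}
There is a constant $E_1$, depending only on $N$, such that
\[\nu_P(Sf|0)<E_1\qquad\text{for }P=(-E_1,E_1)^{2N},\]
whenever $S\geq0$ and $S\int(\alpha-d)\leq1$.
\end{lma}

\begin{proof}
The function $f$ is the sum of the $N$ commuting terms
\[\alpha^{\otimes(r-1)}\otimes(\alpha-d)\otimes d^{\otimes(N-r)} .\]
After a permutation of the coordinates, each of them is at most $(\alpha-d)\otimes W$. By Lemma \ref{lma:rules}, it suffices to bound $\nu_P(S(\alpha-d)\otimes W|0)$.

As in the proof of Lemma \ref{lma:stack}, the difference $d-k^2\vartheta_0$ is a sum of two expressions $B\circ\sigma^{-1}-B$, all of whose terms commute. Also $\alpha$ commutes with $d$. Therefore
\[(\alpha-d)\otimes W\approx(h_\alpha-k^2h_\vartheta)\otimes W,\]
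with a bound that depends only on $N$. Fix a radial function $b\geq0$ on $D(2)$ with compact support and integral $1$. Then $S(h_\alpha-k^2h_\vartheta)=h+tb$, where $h$ is radial with zero integral and $0\leq t\leq1$. Theorem \ref{thm:bound} and Lemma \ref{lma:rules}(1) finish the proof.
\end{proof}

\subsection{A body and a spike}

Put $R=4E_1+2$ and $P=(-R,R)^{2N}$. For a function $G\geq-\eps$ on $\overline P\times[0,1]$ write
\[\mathcal U_\eps(G)=\{(x,I,\theta)\,|\,x\in\overline P,\ \theta\in[0,1],\ -\eps\leq I\leq G_\theta(x)\}.\]

\begin{prop}\label{prop:compress}
Let $H\geq0$ be compactly supported in $Q\times(0,1)$, and let $0<\eps<1$. Let $\beta\geq0$ be a smooth function of integral $1$ with compact support in $(1/2,1)$. For every sufficiently large $k$ there exist:
\begin{enumerate}
\item a smooth function $g\geq0$, supported in $Q_k$, with $k^{-2N}\max g\leq\int H+\eps$;
\item a topological closed ball $A\subset\overline P\times[-\eps,R]\times[0,1]$, of volume at most $\eps(2\vol(P)+1)$, with
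\[A\cap\{\theta\geq1/2\}=\overline P\times[-\eps,\eps]\times[1/2,1];\]
\item a symplectomorphism $\Phi$ of $\hX$, supported in $P\times(-\eps,\infty)\times(0,1)$, with
\[\Phi(\mathcal U_\eps(H))\subset A\cup\{\eps<I\leq\eps+\beta(\theta)g(x)\}.\]
\end{enumerate}
\end{prop}

We call $A$ the body, and the second set in (3) the spike.

\begin{proof}
Subdivide $Q$ into $k^{2N}$ cubes, indexed by $v$. For large $k$ we can choose smooth functions $H_v(\theta)$, compactly supported in $(0,1)$, that dominate $H_\theta$ on the cube $v$ and satisfy
\[k^{-2N}\sum_va_v\leq\int H+\eps,\qquad a_v=\int_0^1H_v\,d\theta .\]
Choose $H_*(\theta)\geq\max H_\theta$ in the same way, and put $S=\int_0^1H_*\,d\theta$. Choose $\alpha$ and $\vartheta_0$ so that $S\int(\alpha-d)\leq1$ and $S\int f\leq\eps$. Let $\vartheta=\vartheta_0^{\otimes N}$, and let $\vartheta_v$ be its translates. Since $f+\sum\vartheta_v=1$ on $Q$, we have
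\[H\leq H_1:=H_*(\theta)f+\sum_vH_v(\theta)\vartheta_v .\]
Let $g=(\sum a_v)\vartheta$. Take a bump function $\beta_1\geq0$ of integral $1$ in $(0,1/2)$, and put
\[H_2=\beta_1(\theta)Sf+\beta(\theta)g .\]

The functions $f$ and $\vartheta_v$ all commute. Hence
\[\phi_{sH_2}^{-1}\phi_{sH_1}=\phi_g^{-s}\phi^s_{\sum a_v\vartheta_v},\]
and by Lemma \ref{lma:stack} this path has $\nu_P=O(1/k)$. For large $k$, Lemma \ref{lma:sweep} gives a symplectomorphism $\Phi_1$, supported in $P\times(-\eps,\infty)\times(0,1)$, that maps $\mathcal U_\eps(H)$ into $\mathcal U_\eps(\eps+H_2)$.

Now apply Lemmas \ref{lma:walls} and \ref{lma:sweep} to the Hamiltonians $\beta_1Sf$ and $0$ on $J=(0,1/2)$, with the coordinate $I$ shifted by $\eps$. We get a symplectomorphism $\Phi_2$, supported in $P\times(0,\infty)\times(0,1/2)$, that maps $\{I\leq\eps+\beta_1Sf\}$ into $\{I\leq R\}$. It does not move the spike. We put $A=\Phi_2(\mathcal U_\eps(\eps+\beta_1Sf))$ and $\Phi=\Phi_2\Phi_1$.
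\end{proof}

\section{Placing a compact set under a graph}\label{sec:empty}

By Alexander duality, a compact subset $K$ of $\R^{2n}$ has connected complement if and only if $\check H^{2n-1}(K;\Z/2)=0$. In that case every homeomorphic copy of $K$ in an open ball or an open box has connected complement there. We also note that a symplectic immersion defined near a compact set, and injective on it, is an embedding of a smaller neighborhood.

\begin{prop}\label{prop:empty}
Let $K\subset\Omega=Q\times(0,T)\times(0,1)$ be compact with connected complement, and let $\eps>0$. There is a smooth function $H\geq0$, compactly supported in $Q\times(0,1)$, with $\int H\leq\vol(K)+\eps$, and a symplectic embedding of a neighborhood of $K$ into $\{0<I<H\}$.
\end{prop}

\begin{proof}
Shrinking the cubes of a fine grid slightly, we find finitely many disjoint closed boxes
\[b=\overline B\times[I_b,I_b+\lambda]\times\overline J\subset\Omega\setminus K\]
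that fill $\Omega\setminus K$ up to an arbitrarily small volume. Any two of the bases $\overline B\times\overline J$ are equal or disjoint, so the boxes are arranged in columns. For each column, fix a closed cube $\Pi\subset B$ of almost full volume, a corner $x_B$ of $\Pi$, and a point $\theta_J\in J$ close to the right end of $J$. Put $J^-=J\cap(-\infty,\theta_J]$. The \emph{axis} of the column is the part of the line $\{x_B\}\times\R\times\{\theta_J\}$ that runs upward from its lowest box.

\smallskip
\emph{Step 1: we may assume that $K$ avoids all the axes.}
Outside the boxes, the axes consist of segments that join consecutive boxes, or join the highest box of a column to the face $\{I=T\}$. The complement of $K$ and the boxes in $\Omega$ is connected. So it contains disjoint arcs that agree with these segments near their ends. The complement of the boxes is simply connected and has dimension at least four. Hence the segments are isotopic in it to the arcs, relative to neighborhoods of their ends.

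This isotopy is induced by a Hamiltonian that vanishes near $\partial\Omega$ and is locally constant near the boxes. Indeed, the isotopy prescribes the differential of the Hamiltonian along the moving arcs. We integrate it downward from the face $\{I=T\}$ in each column, and there is no obstruction because no closed cycle occurs. If $\psi$ is the resulting diffeomorphism, we replace $K$ by $\psi^{-1}(K)$.

Choose a small closed cube $B'\subset B$ around $x_B$ such that $K$ also avoids the \emph{wall}, by which we mean the union of the translates of the axis over $B'$. The wall lies in $\{\theta=\theta_J\}$.

\smallskip
\emph{Step 2: a Hamiltonian for each column.}
We claim that there is a Hamiltonian $G$, compactly supported in the interior of $B\times J^-$, such that $G>-\lambda$, the endpoint $\phi_G$ is supported in $B'$, and $\int G$ is close to $-\vol(b)$.

Tile $\Pi$ by cubes of small side $\kappa$. Let $0\leq\vartheta\leq1$ be a sharp cutoff function of the cube at the corner $x_B$, and let $\vartheta_v$ be its translates. Put
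\[G_0=-\beta(\theta)\sum_v\vartheta_v,\]
where $\beta\geq 0$ is a bump function on $J^-$ with maximum slightly less than $\lambda$ and integral close to $\lambda|J|$. By Lemma \ref{lma:stack}, there is a Hamiltonian $L$ of size $O(\kappa)$ such that $\phi_{G_0}\phi_L$ is the endpoint of the flow of a multiple of $\vartheta$. For small $\kappa$, the Hamiltonian $G=G_0\#L$ has the required properties.

\smallskip
\emph{Step 3: lowering everything above a box.}
On the complement of the box $b$ and the wall, define a map $S_b$ as follows. It equals $\Psi_G$ on $B\times(I_b+\lambda,\infty)\times J^-$, and it is the identity elsewhere. The two definitions agree near the lateral boundary of this region, because $G$ has compact support and $\phi_G$ is the identity outside $B'$. So $S_b$ is a symplectic immersion. It is injective: since $G>-\lambda$, the moved points land in $B\times(I_b,\infty)\times J^-$, and this set contains no other points of the domain.

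We apply the maps $S_b$ to $K$ one after another, from the top to the bottom of each column. After each step the image of $K$ still avoids the wall and the remaining boxes.

Initially $K\subset\{0<I<H\}$ with $H=T$. Suppose that before the step for $b$ the image of $K$ lies in $\{0<I<H\}$, where $H>I_b+\lambda$ over this column and $H=T$ for $\theta$ near $\theta_J$. After the step, the image lies under the graph of the function obtained by replacing $H_\theta$ over $B\times J^-$ with
\[H_\theta\circ(\phi_G^\theta)^{-1}+G_\theta .\]
The new function is smooth, exceeds $I_b$ over the column, and equals $T$ near $\theta_J$. Its integral differs from that of $H$ by $\int G$.

At the end, $\int H$ is as close as we wish to $\vol(\Omega)-\sum_b\vol(b)$, and hence to $\vol(K)$. Finally we multiply $H$ by a cutoff function on $Q\times(0,1)$ that equals $1$ near the projection of the image of $K$.
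\end{proof}

\section{Filling the target}\label{sec:fill}

We now prove Theorem \ref{thm:main}. The volume inequality is clearly necessary, so assume that $\vol(K)<\vol(M)$.

Guth's theorem \cite[Theorem 1]{Gu} states that one polydisk embeds symplectically into another if both its smallest factor and its volume are smaller by a sufficiently large dimensional constant. So there is a constant $C'$ such that every compact subset of $Z(a)$ embeds into $D(C'a)^{n-1}\times D(T)$ for some $T$. Choose $C_n$ so that a ball of capacity $C_n/C'$ in $\hX$ contains the box $\overline P\times[-1,R+1]\times[0,1]$.

Take $a$ with $K\hookrightarrow Z(a)$ and $C_na<c_G(M)$, and rescale the symplectic forms so that $C'a=1$. We may then assume that $K\subset Q\times(0,T)\times(0,1)$. We also regard the above ball as a Darboux ball in $M$.

\subsection{Making the spike thin}

Let $\eps$ be small and $k$ large. By Propositions \ref{prop:empty} and \ref{prop:compress}, a neighborhood of $K$ embeds into $\hX$ so that $K$ lands in the union of a body $A$ and a spike over $Q_k$. The spike has volume at most $\vol(K)+2\eps$.

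The shape of $A$ depends on $k$, so the spike may be too thick to fill the complement of $A$. We therefore apply Proposition \ref{prop:compress} a second time, to the spike alone. We do so in the coordinates
\[\big(kx,\ k^2(I-\eps)/2,\ 2\theta-1\big),\]
in which the symplectic form is multiplied by $k^2$. The second body lies in the union of $A$ and the box
\[A'=k^{-1}\overline P\times[\eps,I_0]\times[1/2,1],\qquad I_0=\eps+2R/k^2 .\]
This box does not depend on the choices made in the second application. Putting $v=\vol(K)+3\eps$, we arrive at the following statement.

\smallskip
$(*)$ Let $\beta'\geq0$ be smooth, of integral $1$, with compact support in $(3/4,1)$. For arbitrarily small $\kappa$, a neighborhood of $K$ embeds into $\hX$ so that $K$ lands in
\[A\cup A'\cup\{I_0<I\leq I_0+\beta'(\theta)g'(x)\},\]
where $g'\geq0$ is supported in $(0,\kappa)^{2N}$ and $\kappa^{2N}\max g'\leq v$.
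\smallskip

The set $A\cup A'$ is compact and contractible, and it lies in the Darboux ball. Hence $M'=M\setminus(A\cup A')$ is connected. Its volume exceeds $v$ if $\eps$ is small and $k$ is large. We fix such $\eps$ and $k$.

\subsection{Threading the spike through $M$}

Choose finitely many disjoint closed Darboux cubes $C_i\subset M'$ of total volume greater than $v$. Choose weights $w_i>0$ with $\sum w_i=1$ and $w_iv<\vol(C_i)$, and distinct points $\theta_i\in(3/4,1)$. Translating the coordinates of $C_i$, we identify it with
\[\overline P_i\times[I_1,I_1+c_i]\times\overline J_i\subset\hX,\qquad I_1=I_0+1 .\]
Here $\theta_i\in J_i$, and the origin of $X$ lies in the open cube $P_i$ very close to its lowest corner. We arrange that a closed cube $\Pi_i\subset P_i$, with lowest corner at the origin, satisfies
\begin{equation}\label{eq:margin}
w_iv<c_i\,|J_i|\vol(\Pi_i).
\end{equation}

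Join the point $(0,I_0,\theta_i)$ on the top face of $A'$ to the point $(0,I_1,\theta_i)$ on the bottom face of $C_i$. We do this by disjoint arcs in $M'$ that avoid the cubes and are vertical near their ends. By the neighborhood theorem for isotropic arcs, there is a symplectic embedding $\iota_i$ into $M$ of a neighborhood of
\[\big(\{0\}\times[I_0,I_1]\times\{\theta_i\}\big)\cup C_i\ \subset\ \hX .\]
It agrees with the Darboux ball near the lower end of the segment, and with the chart of $C_i$ near $C_i$. After shrinking the neighborhoods, their parts in $\{I>I_0\}$ have disjoint images in $M'$.

Apply $(*)$ with $\beta'=\sum\beta_i$, where $\beta_i\geq0$ has integral $w_i$ and is supported very close to $\theta_i$, and with $\kappa$ very small. The spike splits into disjoint pieces
\[\Sigma_i=\{I_0<I\leq I_0+\beta_i(\theta)g'(x)\},\]
and the part of $\Sigma_i$ below the level $I_1$ lies in the domain of $\iota_i$.

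It remains to fold the rest of $\Sigma_i$ into $C_i$. Fill $\Pi_i$, up to a layer of width $\kappa$, by an array of $\mu$ cubes of side $\kappa$. Let $g'_1,\dots,g'_\mu$ be the corresponding translates of $g'$, and put
\[H_i'=\tilde\beta_i(\theta)\,\frac{w_i}{\mu}\sum_{j=1}^\mu g_j' .\]
Here $\tilde\beta_i\geq0$ is a fixed bump function on $J_i$ with integral $1$ and maximum close to $1/|J_i|$. By \eqref{eq:margin}, there is $\eta>0$ such that $\max H_i'<c_i-2\eta$ for all small $\kappa$.

Apply Lemmas \ref{lma:stack} and \ref{lma:sweep} to the Hamiltonians $\beta_ig'$ and $H_i'$, with the coordinate $I$ shifted by $I_1+\eta$. We obtain a symplectomorphism $\Phi_i$, supported in $P_i\times(I_1,\infty)\times J_i$, that maps $\Sigma_i$ into
\[\{I\leq I_1+\eta+H_i'+O(\kappa)\}.\]
For small $\kappa$ it maps $\Sigma_i\cap\{I\geq I_1\}$ into $C_i$, and it fixes the rest of $\Sigma_i$.

We now map a neighborhood of $A\cup A'$ into $M$ by the Darboux ball, and a neighborhood of $\Sigma_i$ by $\iota_i\Phi_i$. These maps agree near the feet of the pieces $\Sigma_i$. Together they define a symplectic immersion that is injective on the compact set in $(*)$. Hence $K\hookrightarrow M$. \qed

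\section{Discussion}

\begin{rmk}
The dimension enters through the inequality $m>(k_q-1)L_q$, where $n=m+4$. The number $k_q$ is the length of one relation supplied by Banyaga's theorem, and we have not computed it. Thus our $n_0$ is not explicit, and Theorem \ref{thm:main} remains open in the finitely many dimensions $6\leq2n<2n_0$. It would be interesting to know whether it already holds in dimension six.
\end{rmk}

\begin{rmk}
The following heuristic is not used in the proofs. In dimension four, the first correction to the volume obstruction is a term of Chern class type, related to the Ruelle invariant. For a flat bundle over a disk with holes, this term receives one contribution from the Euler characteristic of the base and another from the holonomy. In a single fiber direction the second contribution is controlled by the first, as in the Milnor--Wood inequality. Under the diagonal action on $m$ fiber directions it is multiplied by $m$, while the first is unchanged. So the correction loses its sign and cannot obstruct embeddings. Relation \eqref{eq:key} expresses this imbalance.
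\end{rmk}

\begin{rmk}
Theorem \ref{thm:main} limits what any invariant can detect in high dimensions, whether it comes from spectral invariants, from barcodes, or from another source. For compact sets with connected complement, an obstruction other than volume can occur only when $c_Z(K)\geq c_G(M)/C_n$. The optimal value of $C_n$ is unknown. It is larger than $1$, because two balls embed into a ball only if the sum of their capacities is at most its capacity \cite{Gr}.
\end{rmk}

\end{document}
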